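# White-noise scaling of the infinite-temperature Heisenberg magnet with long-range exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** The long-time dynamics of the quantum Heisenberg model at infinite temperature is studied for any spin and any dimension $d$. For exchange decaying as $r^{-\alpha}$ with $d/2<\alpha<d/2+1$, the dynamical exponent is proved to be $z=\alpha-d/2$. Every scaling limit of the pair correlator is then the correlator of a classical precessing field with white-noise initial data. The limit is unique for smooth exchange of large range, and it is an explicit Gaussian for a marginal exchange law. For $d/2+1<\alpha<d/2+2$, which includes $1/r^3$ exchange in three dimensions, the wave-vector-dependent diffusivity is proved to diverge at least as $t^{2/z-1}$ on average. No integrability, decoupling or hydrodynamic assumption is used.

## Introduction

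At infinite temperature the equilibrium state is the normalized trace $\tau$, and spin transport is described by the function

$$C(r,t)=\tau\big[s^1_0\,s^1_r(t)\big],\qquad A(t)=e^{iHt}Ae^{-iHt},\tag{1}$$

$$H=-\frac{c_S}{2}\sum_{x\ne y}J_{x-y}\,\vec s_x\cdot\vec s_y .\tag{2}$$

Here $\vec s_x=\vec S_x/c_S$ and $c_S^2=S(S+1)/3$. Upper indices on vectors label components. The exchange $J$ on $\mathbb Z^d$ is real, even and square summable, with $J_0=0$.

We work in a periodic box of odd side $N$. The limit $N\to\infty$ is taken first, along any subsequence on which (1) converges. Such subsequences exist because $C$ and $\dot C$ are uniformly bounded. The structure factor $\hat C(k,t)=\sum_re^{-ik\cdot r}C(r,t)$ is real and bounded by one. Statements about it hold for almost every $k$.

Chertkov and Kolokolov [1] argued that at long times (1) becomes the correlator of a classical vector field with Gaussian initial data. Scale invariance of that problem gave them $z=7/2$ and $C(0,t)\propto t^{-6/7}$ for short-range exchange in $d=3$. They assumed that ultraviolet divergences are harmless. Later approximate calculations for short-range exchange find ordinary diffusion instead [2,3].

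Transport exponents have recently been proved for the integrable spin-$\frac12$ chain (see [4] and references there). For power-law XY models, Lévy-flight theory predicts the exponent $2\alpha-d$ when $d/2<\alpha<d/2+1$, and diffusion for larger $\alpha$ [5,6]. The isotropic power-law chain has been studied numerically [7,8], with diffusion expected eventually for $\alpha>2$ [8]. We know of no earlier proof of a dynamical exponent for a non-integrable Heisenberg magnet on $\mathbb Z^d$.

We show that the picture of [1] becomes a theorem when the exchange decays slowly enough. Let

$$J_r=K(r)+O(|r|^{-\alpha-1}),\qquad z=\alpha-d/2 ,\tag{3}$$

where $K\not\equiv0$ is even, smooth away from the origin and homogeneous of degree $-\alpha$. It may change sign, and the short-range part of $J$ is arbitrary. The value of $z$ in (3) is what the scaling argument of [1] suggests for this exchange. There are four results, each valid for all $S$ and $d$.

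**(i) Classical limit.** Assume either (3) with $0<z<1$ and $T=L^z$, or the Kac form $J_r=L^{-d/2}K(r/L)$ with even $K\in C_c^\infty$ and $T=1$. Fix $t_0>0$. Every sequence $L\to\infty$ has a subsequence along which

$$L^{-d}\sum_{x,y}f(x/L)g(y/L)\,C(x-y,Tt)\to\mathbb E\big[\phi^1_0(f)\,\phi^1_t(g)\big]\tag{4}$$

for all $f,g\in C_c^\infty$ and $0\le t\le t_0$. The classical field $\vec\phi_t$ is a Gaussian white noise at each time and solves

$$\partial_t\vec\phi=\vec\phi\times(K*\vec\phi)\tag{5}$$

in the sense of (14) below. In the Kac case the solution is determined by its initial data, and no subsequence is needed.

**(ii) Dynamical exponent.** Assume (3) with $0<z<1$. Take $0<\theta\le1$ with $\theta<1/z-1$, and put $\kappa(k)=2\int K(r)^2(1-\cos k\cdot r)\,dr\asymp|k|^{2z}$. Then

$$1-\hat C(k,t)=\tfrac12\kappa(k)t^2\Big[1+O\big((|k|^zt)^{2\theta}\big)+o(1)\Big],\tag{6}$$

where $o(1)\to0$ as $k\to0$, uniformly in $t$. Hence the time in which mode $k$ loses a small fixed fraction of its correlation is of exact order $|k|^{-z}$. The exponent is half the Lévy-flight value.

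**(iii) Marginal exchange.** Let $J_r=|r|^{-d/2}(\ln|r|)^{-\sigma}$ for $|r|\ge2$, with $\sigma>1/2$, and put $U=\sum_{|r|>L}J_r^2$. For smooth $f$ supported in the unit ball with $\int f^2=1$,

$$\lim_{L\to\infty}L^{-d}\sum_{x,y}f(x/L)f(y/L)\,C\big(x-y,\,t/\sqrt U\big)=e^{-t^2}.\tag{7}$$

**(iv) Superdiffusion.** Assume (3) with $1<z<2$. Define $D(t)=\operatorname{ess\,sup}_k[1-\hat C(k,t)]/(|k|^2t)$. Then, for all large $t$,

$$\int_0^tD(s)\,\frac{ds}{s}\ \ge\ c\,t^{2/z-1},\qquad c>0 .\tag{8}$$

Short-range exchange of fixed range is not covered. The law $t^{-6/7}$ is neither proved nor disproved here.

## Collective-field representation

For operators write $\|A\|_p=\tau(|A|^p)^{1/p}$ and $\|A\|=\|A\|_2$. These norms are invariant under the evolution and obey Hölder's inequality. For lattice functions $\|\cdot\|$ is the $\ell^2$ norm. Constants implied by $\lesssim$ do not depend on $N$, $L$ or $k$.

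For a function $f$ and an antisymmetric kernel $g$, define

$$\vec M(f)=\sum_xf_x\vec s_x,\qquad \vec Q(g)=\tfrac12\sum_{x,y}g_{xy}\,\vec s_x\times\vec s_y .$$

Thus $Q^3(g)=\sum g_{xy}s^1_xs^2_y$. The equation of motion $\dot{\vec s}_x=\sum_yJ_{x-y}\vec s_x\times\vec s_y$ and the relation $\tau(s^a_xs^b_y)=\delta_{ab}\delta_{xy}$ give

$$\dot{\vec M}(f)=\vec Q(b_f),\quad b_f(x,y)=J_{x-y}(f_x-f_y),\quad \|M^a(f)\|=\|f\|,\quad\|Q^a(g)\|=\|g\| .\tag{9}$$

For $f\wedge g=f\otimes g-g\otimes f$ one has exactly $Q^3(f\wedge g)=M^1(f)M^2(g)-M^1(g)M^2(f)$, and cyclically. So the equations for the fields $\vec M$ close whenever $b_f$ is close in $\ell^2$ to a finite sum of such products.

To make this precise, let $\mathcal D$ be a dense subspace, with a countable algebraic basis, of a real Hilbert space $\mathcal H$. Let $\beta$ map $\mathcal D$ linearly to antisymmetric elements of $\mathcal H\otimes\mathcal H$. Suppose that for each $L$ we have a time unit $T$ and a linear map $\iota:\mathcal D\to\ell^2(\mathbb Z^d)$ with the following properties as $L\to\infty$.

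- **(a)** $\langle\iota f,\iota g\rangle\to\langle f,g\rangle$ and $\sup_x|(\iota f)_x|\to0$.
- **(b)** For each $f\in\mathcal D$ and $\epsilon>0$ there is a finite sum $\beta^\epsilon$ of terms $g\wedge h$, with $g,h\in\mathcal D$, such that $\|\beta f-\beta^\epsilon\|<\epsilon$ and $\limsup\|Tb_{\iota f}-(\iota\otimes\iota)\beta^\epsilon\|<\epsilon$.

By a diagonal choice we take $N=N(L)$ so large that (a) and (b) hold in the box and the smeared pair correlators differ by $o(1)$ from their infinite-volume values.

Let $\vec\xi$ be white noise over $\mathcal H$, with law $\mu$ and $\mathbb E\,\xi^a(f)\xi^b(g)=\delta_{ab}\langle f,g\rangle$. Put $\vec q(f\wedge g)=\vec\xi(f)\times\vec\xi(g)$. Each component of $\vec q$ extends to an isometry from antisymmetric kernels into $L^2(\mu)$. Its $L^p$ norms are bounded by multiples of the $L^2$ norm, as for any Gaussian quadratic form. Let $\mathcal L$ be the first-order differential operator defined by

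$$\mathcal L\,\vec\xi(f)=\vec q(\beta f).\tag{10}$$

For a real polynomial $F$ in the variables $\xi^a(f)$, let $\hat F$ be the operator obtained by substituting $M^a(\iota f)$, in symmetric order.

Expand the trace of any word in the $M^a(\iota f)$ over lattice sites. Terms in which a site occurs once vanish. Terms in which a site occurs three or more times contribute $o(1)$, by (a). The remaining pairings give Wick's formula; this is the quantum central limit theorem [9]. Therefore $\|\hat F\|_p\to\|F\|_{L^p(\mu)}$ for even $p$, and a change of ordering changes $\hat F$ by $o(1)$ in these norms.

By (9), $T\,d\hat G/dt$ is a finite sum of terms $A\,Q^a(Tb_{\iota f})\,B$, where $A$ and $B$ are words. For any kernel $g$,

$$\big|\tau\big[\hat F\,(A\,Q^a(g)B)(t)\big]\big|\le\|\hat F\|_4\,\|A\|_8\,\|g\|\,\|B\|_8 .\tag{11}$$

Hence the functions $\tau[\hat F\hat G(Tt)]$ are uniformly Lipschitz in $t$. Along a subsequence they converge for all $F$, $G$ and $t$. The limit is bounded by $\|F\|_{L^2}\|G\|_{L^2}$, so

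$$\lim\tau\big[\hat F\,\hat G(Tt)\big]=\mathbb E[F\,P_tG]\tag{12}$$

for a weakly continuous family of contractions $P_t$ on $L^2(\mu)$, with $P_0=1$.

Clearly $P_t1=P_t^*1=1$. Also $\tau[\hat F^2\hat G^2(Tt)]\ge0$. Polynomials are dense in $L^4(\mu)$, so their squares are dense among nonnegative functions in $L^2(\mu)$. Thus $P_t$ preserves positivity.

Now integrate the time derivative of the left side of (12), and replace each $Tb_{\iota f}$ by $(\iota\otimes\iota)\beta^\epsilon$. By (11) the error is $O(\epsilon)$, and after the replacement (12) applies. Letting $\epsilon\to0$ gives

$$\frac{d}{dt}\,\mathbb E[F\,P_tG]=\mathbb E[F\,P_t\mathcal LG].\tag{13}$$

This extends to all $F\in L^2(\mu)$, and to smooth $G$ of finitely many variables with polynomially bounded gradient. The reason is that polynomials are dense in the Gaussian Sobolev space $W^{1,4}$, while $\vec q(\beta f)\in L^4(\mu)$.

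## Classical equation of motion

To prove (i), take $\mathcal H=L^2(\mathbb R^d)$ and let $\mathcal D\subset C_c^\infty$ be dense in $H^1$. Put

$$(\iota f)_x=L^{-d/2}f(x/L),\qquad \beta f(x,y)=K(x-y)\,[f(x)-f(y)] .$$

Then

$$\|\beta f\|^2=\int K(r)^2\,\|f-f(\cdot+r)\|^2\,dr\lesssim\|f\|_{H^1}^2 .$$

For a power law, convergence at large $r$ needs $z>0$ and convergence at small $r$ needs $z<1$. The second condition is what removes the ultraviolet problem of [1].

On the lattice,

$$Tb_{\iota f}(x,y)=L^{-d}K_L\big((x-y)/L\big)\,[f(x/L)-f(y/L)],\qquad K_L(u)=TL^{d/2}J_{Lu}.$$

The kernels $K_L$ converge to $K$ locally uniformly away from zero. They are bounded by a multiple of $|u|^{-\alpha}$, or of $|K(u)|$ in the Kac case. Convergence of Riemann sums therefore gives (a) and (b).

By a solution of (5) we mean a measurable process $\vec\phi_t$ that is a white noise at each time and satisfies, for every $f\in C_c^\infty$, almost surely,

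$$\vec\phi_t(f)=\vec\phi_0(f)+\int_0^t\vec q(\beta f)[\vec\phi_s]\,ds .\tag{14}$$

For smooth $K$ the integrand equals $\langle f,\vec\phi_s\times K*\vec\phi_s\rangle$. For singular $K$ this is the symmetrized weak form used for white-noise solutions of two-dimensional fluid equations [10].

We use the superposition principle of Ambrosio and Trevisan ([11], Theorem 7.1). Let $\nu_t$, $0\le t\le t_0$, be weakly continuous probability measures on $\mathbb R^\infty$. Let $c$ be a Borel vector field with $\iint|c^i|\,d\nu_t\,dt<\infty$ for each $i$. Suppose that

$$\frac d{dt}\int G\,d\nu_t=\int c\cdot\nabla G\,d\nu_t$$

for every bounded smooth $G$ of finitely many coordinates with bounded gradient. Then there is a random path with one-time laws $\nu_t$ that solves $\dot\eta=c(\eta)$ coordinatewise.

Choose coordinates $\xi^a(f_i)$, where $f_i$ is an orthonormal algebraic basis of $\mathcal D$. The properties of $P_t$ show that

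$$\int F(\xi)G(\eta)\,d\nu_t=\mathbb E[F\,P_tG]$$

defines weakly continuous probability measures on pairs $(\xi,\eta)$. Both marginals equal $\mu$, and $\nu_0$ is carried by the diagonal. Take $c=0$ on the $\xi$ coordinates and $c=\vec q(\beta f_i)[\eta]$ on the $\eta$ coordinates. Integrability follows from $\int|c^i|\,d\nu_t\le\|\beta f_i\|$. The continuity equation is (13) for product test functions, and it follows for the others by approximation.

We obtain a process $\vec\phi_t$ satisfying (14), for which $(\vec\phi_0,\vec\phi_t)$ has law $\nu_t$. Equation (12) with linear $F$ and $G$ is then (4). Both (4) and (14) extend from $\mathcal D$ to $C_c^\infty$ by continuity in $H^1$.

It remains to prove uniqueness for $K\in C_c^\infty$. We use an iteration of the kind familiar for infinite classical lattices [12]. Fix an integer $m>d/2$ and a smooth partition of unity by lattice translates $\chi_j$ of a compactly supported function. Put $|\phi|_j=\|\chi_j\vec\phi\|_{H^{-m}}$. For white noise, all moments of $|\phi|_j$ are finite and independent of $j$. Multiplication by a $C^m$ function is bounded on $H^{-m}$, so for some fixed $\rho$,

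$$|\phi\times K*\psi|_j\lesssim|\phi|_j\sum_{|i-j|\le\rho}|\psi|_i .$$

Let $\phi$ and $\phi'$ be two solutions with the same initial data. Set

$$w_n(t)=\max_{|j|\le n}|\phi_t-\phi'_t|_j,\qquad a_n(t)=\max_{|j|\le n}\big(|\phi_t|_j+|\phi'_t|_j\big).$$

Then $w_n\le a_n$ and $w_n(t)\le C\int_0^ta_{n+\rho}\,w_{n+\rho}\,ds$. Iterating $p$ times gives

$$w_n(t)\le\frac1{p!}\Big[C\int_0^t\big(1+a_{n+p\rho}^2\big)\,ds\Big]^p .$$

The moment of order $8d$ gives $\mathbb E\,a_n^2\lesssim n^{1/4}$. So the bracket is at most $p^{1/2}$ with probability tending to one as $p\to\infty$. Since $p^{p/2}/p!\to0$, we get $w_n=0$.

Any two solutions can be coupled so that they share their initial data and are conditionally independent given those data. They must then coincide. The solution is therefore a function of its initial data, and the limit (4) does not depend on the subsequence. This proves (i).

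Earlier derivations of Landau–Lifshitz dynamics from quantum spins [13] follow a macroscopic magnetization. Here that magnetization vanishes, and (5) governs its fluctuations.

## Scaling laws

**The range $0<z<1$.** Take $f_x=N^{-d/2}e^{ik\cdot x}$, with $k$ in the dual lattice and $0<|k|\le1$, and put $M=M^3(f)$. In the box, $\hat C(k,t)=\tau[M^\dagger M(t)]$. Its second moment has the classical value [14]

$$m_2=\|\dot M\|^2=2\sum_rJ_r^2(1-\cos k\cdot r).$$

After $N\to\infty$, Riemann sums give $m_2=\kappa(k)(1+o(1))$. Since $\partial_t^2\hat C=-m_2+\frac12\|\dot M(t)-\dot M\|^2$,

$$1-\hat C(k,t)=\tfrac12m_2t^2-\tfrac12\int_0^t(t-s)\,\|\dot M(s)-\dot M\|^2\,ds .\tag{15}$$

We must show that $\dot M$ itself changes only on the time scale $|k|^{-z}$.

For an even function $G$, put $\gamma(u)=G_u(e^{ik\cdot u}-1)$ and $g_{xy}=f_y\gamma(x-y)$, and write $Q_G=Q^3(g)$. Then $\dot M=Q_J$ and $\|Q_G\|=\|\gamma\|$. We claim that

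$$\|\dot Q_G\|\lesssim\Big(\sum_rJ_r^2\,\|\gamma-\gamma(\cdot+r)\|^2\Big)^{1/2}+\Big|\sum_uJ_u\gamma(u)\Big| .\tag{16}$$

Differentiating the first spin in $\sum g_{xy}s^1_xs^2_y$ gives

$$\sum_{x,w,y}c_{xwy}\,s^2_xs^3_ws^2_y,\qquad c_{xwy}=J_{x-w}(g_{xy}-g_{wy}).$$

Here $\sum|c_{xwy}|^2$ is exactly the first sum in (16). For $y=x$, write $s^2_xs^2_x$ as $1$ plus a traceless operator. For $y=w$, the product $s^3_ws^2_w$ is already traceless.

Products of traceless factors on different sets of sites are orthogonal, and each set occurs a bounded number of times. So the two-site and three-site terms have squared norm $\lesssim\sum|c_{xwy}|^2$. The remaining one-site term is $\sum_w(\sum_xJ_{x-w}g_{xw})s^3_w$, with norm $|\sum_uJ_u\gamma(u)|$. The second spin is treated in the same way. This proves (16).

Now decompose $K$ into pieces $G^\ell_u=K(u)\psi(u/\ell)$, with $\ell=1,2,4,\dots\le N/8$. Here $\psi$ generates a smooth radial dyadic partition of unity and is supported in $\frac12\le|u|\le2$. By (3), the remainder $J-\sum G^\ell$ contributes an operator of norm $O(|k|+N^{-z})$ to $\dot M$.

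For the piece $\ell$, put $\lambda=\min(\ell,1/|k|)$. On its support, $|\gamma|\lesssim\ell^{-\alpha}|k|\lambda$ and $|\nabla\gamma|\lesssim\ell^{-\alpha}|k|$. Hence

$$\|\gamma\|\lesssim\ell^{-z}|k|\lambda,\qquad\|\gamma-\gamma(\cdot+r)\|\lesssim\ell^{-z}|k|\min(|r|,\lambda).$$

Since $0<z<1$, we have $\sum_rJ_r^2\min(|r|,\lambda)^2\lesssim\lambda^{2-2z}$. The Cauchy–Schwarz inequality on the support of $\gamma$ gives $|\sum J_u\gamma(u)|\lesssim\ell^{-z}\|\gamma\|$. So (16) yields $\|\dot Q_{G^\ell}\|\lesssim\ell^{-z}|k|\lambda^{1-z}$, and

$$\|Q_{G^\ell}(t)-Q_{G^\ell}\|\lesssim\ell^{-z}|k|\lambda\,\min(1,t\lambda^{-z})\le t^\theta|k|\,\ell^{-z}\lambda^{1-z\theta}.$$

Because $z+z\theta<1$, the sum over $\ell$ is geometric on both sides of $\ell=1/|k|$. Therefore

$$\|\dot M(t)-\dot M\|\lesssim|k|^z(|k|^zt)^\theta+|k|+N^{-z}.\tag{17}$$

Insert (17) into (15). The resulting bounds are continuous in $k$, so they pass to the weak limit $N\to\infty$. This proves (6).

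To read (6) in real space, let $w$ be the Fourier transform of a smooth, even, compactly supported probability density. For a large constant $A$, all $t\ge1$ and all $\ell\ge At^{1/z}$,

$$1-\sum_rw(r/\ell)\,C(r,t)\asymp t^2\ell^{-2z}.$$

At $\ell=At^{1/z}$ the weight inside the window is thus bounded away from both zero and one. The autocorrelator averaged over this window is of exact order $t^{-d/z}$, and in particular

$$\max_r|C(r,t)|\ge c\,t^{-d/z}.$$

This is the counterpart of the power $t^{-6/7}$ in [1].

**The marginal case.** Here $U\asymp(\ln L)^{1-2\sigma}$, while one dyadic shell beyond $L$ contributes only $O(\delta^2)$ to $U$, with $\delta=(\ln L)^{-\sigma}$. Take $T=U^{-1/2}$, so that $T\delta\to0$.

Let $\mathcal H=\mathbb Re_0\oplus L^2(0,1)$, and let $\mathcal D$ be spanned by $e_0$ and the indicators of rational intervals. For $|y|>L$ put $u_y=U^{-1}\sum_{L<|r|\le|y|}J_r^2$. Define

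$$(\iota e_0)_x=L^{-d/2}f(x/L),\qquad(\iota g)_y=T\,J_y\,g(u_y)\,\mathbf 1_{|y|>L},$$

$$\beta e_0=e_0\wedge\mathbf 1_{(0,1)},\qquad\beta g(u,v)=g(u)\mathbf 1_{u<v}-g(v)\mathbf 1_{v<u}.$$

Under $y\mapsto u_y$ the weights $J_y^2/U$ converge to Lebesgue measure, which gives (a).

For (b), let $e$ be $\iota e_0$ or the image of an interval indicator. Write $|x|_L=\max(|x|,L)$ and

$$b^*_e(x,y)=e_xJ_y\mathbf 1_{|y|>|x|_L}-e_yJ_x\mathbf 1_{|x|>|y|_L}.$$

We show that $\|b_e-b_e^*\|\lesssim\delta$. By antisymmetry we may assume $|y|\ge|x|$.

If $|y|>2|x|_L$, the difference is $(J_{x-y}-J_y)e_x-J_{x-y}e_y$, and $|J_{x-y}-J_y|\lesssim J_y|x|_L/|y|$. Sum the square of the first term over $y$ and of the second over $x$. Each gives $O(\delta^2\|e\|^2)$.

If $|y|\le2|x|_L$, then $b_e^*$ involves one shell in $y$ and contributes $O(\delta^2\|e\|^2)$. To bound $b_e$, group the sites by $R\le|x|_L<2R$, with $R=2^jL$. In each group $e$ is smooth on the scale $R$, apart from jumps across at most two spheres. Hence, for $r=y-x$,

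$$\sum_x|e_x-e_{x+r}|^2\lesssim w_R\,|r|/R .$$

Here $w_R=\mathbf 1_{R=L}$ for $\iota e_0$, and $w_R=(\ln R)^{-2\sigma}/U$ otherwise. In both cases $\sum_Rw_R\lesssim1$. Since $\sum_{|r|\le6R}J_r^2|r|/R\lesssim\delta^2$, the bound follows.

Now $Tb^*_{\iota e_0}=\iota e_0\wedge\iota\mathbf 1$ exactly. For $Tb^*_{\iota g}$, replace the step $\mathbf 1_{u<v}$ by a staircase on a grid of mesh $h$. This changes only the diagonal cells, whose total weight tends to $h$. So (b) holds and (13) is available.

Split $(0,1)$ into $n$ equal intervals $I_j$. Put $\vec X=\vec\xi(e_0)$ and $\vec\Delta_j=\vec\xi(\mathbf 1_{I_j})$. Then

$$\mathcal L\vec X=\vec X\times\sum_i\vec\Delta_i,\qquad\mathcal L\vec\Delta_j=\vec\Delta_j\times\sum_{i>j}\vec\Delta_i+\vec A_j,\tag{18}$$

where $\vec A_j=\vec q\big(\operatorname{sgn}(v-u)\mathbf 1_{I_j\times I_j}\big)$ and $\mathbb E|\vec A_j|^2=3/n^2$.

Let $R(\vec a)$ be the exponential of the map $\vec x\mapsto\vec x\times\vec a$. Without the terms $\vec A_j$, the system (18) is solved by

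$$\vec\Delta_j(t)=R(t\vec\Delta_n)\cdots R(t\vec\Delta_{j+1})\vec\Delta_j,\qquad\vec X(t)=\vec Y_t:=R(t\vec\Delta_n)\cdots R(t\vec\Delta_1)\vec X ,$$

as differentiation shows. Therefore

$$(\mathcal L-\partial_t)\vec Y_t=\sum_j(\vec A_j\cdot\partial_{\Delta_j})\vec Y_t .$$

Reflecting $I_j$ preserves $\mu$, fixes $\vec X$, all $\vec\Delta_i$ and the other $\vec A_i$, and reverses $\vec A_j$. So the terms of this sum are orthogonal. Each is bounded by $t|\vec X||\vec A_j|$, and the sum has $L^2$ norm at most $3t/\sqrt n$.

Differentiate $\mathbb E[\vec X\cdot P_s\vec Y_{t-s}]$ in $s$, using (13), and integrate from $0$ to $t$. This gives

$$\tfrac13\mathbb E[\vec X\cdot P_t\vec X]=\tfrac13\mathbb E[\vec X\cdot\vec Y_t]+O(t^2n^{-1/2})=\big(1-t^2/n+O(n^{-2})\big)^n+O(t^2n^{-1/2}).$$

The last step uses the independence and isotropy of the $\vec\Delta_j$. As $n\to\infty$ the right side tends to $e^{-t^2}$. Every subsequence has this same limit, which proves (7).

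**The range $1<z<2$.** Now $\|\dot M\|$ is dominated by short distances and the preceding method fails. We instead test $\dot M$ against a product of two slow variables. Products of conserved quantities were used to bound diffusion in [15]. Here the factors need not be conserved, because their motion is bounded by the quantity we wish to estimate.

In the box, expand an operator in Bohr frequencies, $A(t)=\sum_\omega e^{i\omega t}A_\omega$, and define

$$\mathcal E(A)=\sum_\omega|\omega|\,\|A_\omega\|^2=\frac1\pi\int_0^\infty\|A(t)-A\|^2\,\frac{dt}{t^2}.\tag{19}$$

For Hermitian $V$ and $B$, the Cauchy–Schwarz inequality gives $|\tau(V\dot B)|^2\le\mathcal E(V)\mathcal E(B)$.

Choose $a\in\mathbb Z^d\setminus\{0\}$ with $K(a)\ne0$. Choose a smooth $g\ge0$ with $\int g^2=1$ and with support so small that $a+\operatorname{supp}g-\operatorname{supp}g$ avoids the origin and $K$ has a fixed nonzero sign there. For integer $L$ put

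$$g_x=L^{-d/2}g(x/L),\quad h_x=g_{x+La},\quad B=M^3(g),\quad V=\sin M^1(g)\,\sin M^2(h).$$

The two factors of $V$ have disjoint supports and operator norm at most one. Duhamel's formula gives $\|\sin X-\sin Y\|\le\|X-Y\|$ for Hermitian $X$ and $Y$. By translation and rotation invariance, $\|V(t)-V\|\le2\|B(t)-B\|$. Thus $\mathcal E(V)\le4\mathcal E(B)$, and

$$\mathcal E(B)\ge\tfrac12\,|\tau(V\dot B)| .\tag{20}$$

The right side is a static average. In $\dot B=\sum J_{x-y}(g_x-g_y)s^1_xs^2_y$, only terms with $x\in\operatorname{supp}g$ and $y\in\operatorname{supp}h$ contribute to it. In any other term, one of the two spins multiplies a function of a different component, or the identity, and has zero trace. Moreover

$$\tau\big[s^1_x\sin M^1(g)\big]=\tau\big[s^1\sin(g_xs^1)\big]\prod_{w\ne x}\tau\big[\cos(g_ws^1)\big]=g_x\,e^{-1/2}(1+o(1)),$$

uniformly in $x$, and likewise for $h$. By (3),

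$$\tau(V\dot B)=e^{-1}L^{-z}\Big[\iint K(a+u-v)\,g(u)^2g(v)\,du\,dv+o(1)\Big].$$

The integral is nonzero. So $\mathcal E(B)\ge c_1L^{-z}$ for large $L$, uniformly in large $N$. This bound survives $N\to\infty$ by dominated convergence in (19).

In infinite volume,

$$\|B(s)-B\|^2=2\int|\hat g(k)|^2\,[1-\hat C(k,s)]\,\frac{dk}{(2\pi)^d}\lesssim\min\big(1,\;sD(s)L^{-2}\big).$$

Splitting the integral (19) at $s=t$ gives

$$c_1L^{-z}\le C L^{-2}\int_0^tD(s)\,\frac{ds}s+\frac Ct .$$

The choice $L=\lfloor(c_1t/2C)^{1/z}\rfloor$ proves (8).

In this range $D(t)$ is finite, since $1-\hat C\le m_2t^2/2\lesssim|k|^2t^2$. It also obeys $2tD(t)\le\sum_r|r|^2|C(r,t)|$. So (8) implies

$$\limsup_{t\to\infty}\;t^{-2/z}\sum_r|r|^2\,|C(r,t)|>0 .$$

In particular, no diffusive bound $1-\hat C(k,t)\le D_0|k|^2t$ holds for $d/2+1<\alpha<d/2+2$. For $1/r^3$ exchange in three dimensions, $D$ grows at least as $t^{1/3}$ in the averaged sense (8).

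Several questions remain open. Inequality (8) involves a supremum over wave vectors and does not determine the Green–Kubo coefficient at $k=0$. It cannot be an equality in general, since the Haldane–Shastry chain has $d=1$, $\alpha=2$ and ballistic transport (see [8]). For $0<z<1$ we have determined the time scale and the onset of relaxation, but not the large-time tail of the scaling function or the unaveraged value $C(0,t)$. Uniqueness of (5) for a singular kernel is also not proved.
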